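# Small hard stars are nonlinearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fournodavlos and Schlue conjectured that small static stars in Christodoulou's hard-phase model are orbitally stable in spherical symmetry. We disprove the conjecture. Every sufficiently small hard star has spherically symmetric perturbations, arbitrarily small in $C^\infty$, whose pressure becomes negative in finite time. The instability comes from a resonance between four radial modes and the sound rays that bounce between the centre and the surface.

## 1. Introduction

In the hard phase of Christodoulou's model [C2], the pressure and density satisfy $p=\rho-1$. An irrotational flow has a potential $\phi$, and the Einstein–Euler system is the Einstein system with
$$T_{\mu\nu}=\partial_\mu\phi\,\partial_\nu\phi+p\,g_{\mu\nu},\qquad \Box\phi=0,\qquad p=\tfrac12(\sigma^2-1),\qquad \sigma^2=-\nabla^\mu\phi\nabla_\mu\phi .$$
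On the surface of a star, $p=0$ and the flow is tangent to the surface. The exterior is Schwarzschild. We call this free boundary problem the *hard-phase equations*. They make sense for either sign of $p$, but the fluid is in the hard phase only while $p\ge0$.

Fournodavlos and Schlue [FS] constructed static solutions of small radius, the small hard stars. They proved that the second variation of the mass at fixed particle number is positive, and that linear perturbations stay bounded. Their Conjecture 1.1 states that spherically symmetric data close to such a star, in a suitable norm, give a global solution that stays in the hard phase and stays close to the star.

**Previous results.** Local well-posedness is due to Kind–Ehlers [KE] and Christodoulou [C2] in spherical symmetry, and to Miao–Shahshahani [MS] in general. Hao–Miao [HM] proved that hard stars of small central density have no growing mode. They also proved that those of large central density are linearly and nonlinearly unstable. Hao–Xu [HX] proved a turning point principle for linear stability. The instabilities in these works come from growing modes, and to my knowledge the conjecture has remained open.

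We describe data on a slice of constant Schwarzschild time by the radius $R$, the density $\rho$ and the radial velocity $\mathrm v$. Their distance from a static star $(R_*,\rho_*)$ is
$$\operatorname{dist}_s=|R-R_*|+\|\rho(R\,\cdot)-\rho_*(R_*\,\cdot)\|_{C^s[0,1]}+\|\mathrm v(R\,\cdot)\|_{C^s[0,1]} .$$

**Theorem.** *There is $R_\circ>0$ with the following property. Consider any static hard star of radius $R_*<R_\circ$, any integer $s\ge1$ and any $\varepsilon>0$. Then the hard-phase equations have a smooth spherically symmetric solution on a finite time interval such that:*

1. *initially $p>0$ in the interior, $\partial_rp<0$ on the surface, and $\operatorname{dist}_s<\varepsilon$;*
2. *at a later time, $p<0$ at some interior point;*
3. *the radius and the Hawking mass function stay within $\varepsilon$ of their static values throughout.*

By uniqueness, these data have no global smooth development in the hard phase. **The conjecture is therefore false for every norm that is dominated by some $C^s$ norm.** The static pressure is positive inside the star and has nonzero slope at the surface. So before the solution leaves the hard phase, $\operatorname{dist}_1$ reaches a positive value that depends only on $R_*$.

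As the conjecture permits, we do not fix the particle number: our solutions have the mass of an arbitrarily nearby static star. We make no claim about generic data, or about the two-phase evolution after the hard phase is left.

**Mechanism.** Following a radial sound ray from the surface through the centre and back defines a return map. We excite four modes of amplitude $\epsilon$ whose frequencies sum to a multiple of the bounce frequency. The rays then converge at a rate of order $|\Lambda|\epsilon^4$, for a coefficient $\Lambda$, and they compress a small seed wave until the pressure changes sign.

The main difficulty is to show that $\Lambda\ne0$. At high frequency the surface obeys the dispersive Hunter–Saxton equation, which has a conservation law that forbids this focusing. We show that the gravitational interaction at the centre of the star breaks that law.

**Related ideas.** A footnote in [FS] notes that characteristics might accumulate after many reflections. Such focusing is known for linear waves in a cavity with a prescribed moving wall [LP]. Resonant transport terms produce growth of high Sobolev norms in [MM, LMMT]. Turbulent instabilities in general relativity are proved in [Mo], for data small in a low-regularity norm, and in [KM], for a model equation. Here the data are small in every norm, and the growth occurs in a fixed low norm. I also use straightening of characteristics as in [PT], the reciprocal transformation for Hunter–Saxton (see [HNW]), and a two-norm bootstrap in the spirit of [GS].

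## 2. The equations

Measure lengths and $\phi$ in units of the radius of a static star, and let $G$ be $4\pi$ times the square of that radius. Throughout, $0<G<G_0$, where $G_0$ is a small absolute constant.

### Polar coordinates

Write the metric as $-gc\,dt^2+\mu^{-1}dr^2+r^2\mathring\gamma$, where $\mu=c/g=1-2Gm/r$. The equations are
$$(r^2\phi_t/c)_t=(r^2c\,\phi_r)_r,\qquad g_r=Grg\,(\phi_t^2/c^2+\phi_r^2),\qquad (rc)_r=g(1-Gr^2). \tag{2.1}$$
With regularity at the centre, they imply
$$m_t=r^2\mu\,\phi_t\phi_r,\qquad \frac{c_r}{c}=\frac1r\Big(\frac{1-Gr^2}{\mu}-1\Big). \tag{2.2}$$
The boundary conditions are
$$m=M,\qquad \sigma^2=\mu(\phi_t^2/c^2-\phi_r^2)=1\qquad\text{at } r=R(t). \tag{2.3}$$
The kinematic condition $R_t=-c^2\phi_r/\phi_t$ follows from these.

The static star has $\phi=t$ and $R=1$, with $g_0c_0=1$ at $r=1$. The functions $g_0,c_0$ are even in $r$ and analytic in $(G,r)$ for $|r|\le2$. They equal $1$ when $G=0$. We always take $M=m_0(1)$. Except in Section 6, we normalise time by $g(t,0)=g_0(0)$.

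### Bondi coordinates

Following [C1], write the metric as $-gc\,du^2-2g\,du\,dr+r^2\mathring\gamma$, with $u=t$ at the centre. All quantities are determined by $h=(r\phi)_r$:
$$\phi=\frac1r\int_0^rh,\qquad \theta=h-\phi=r\phi_r,\qquad g=g_0(0)\exp\Big(G\int_0^r\frac{\theta^2}{r}\Big),$$
$$c=\frac1r\int_0^rg\,(1-Gr^2),\qquad \xi=\int_0^rc\,\phi_r .$$
Again $c/g=1-2Gm/r$. The problem becomes
$$h_u=\tfrac12(ch_r+c_r\theta),\qquad\quad m=M\ \text{ and }\ \theta\xi=gr^2\quad\text{at }r=R. \tag{2.4}$$
Solutions satisfy
$$2r\phi_u=\xi+c\theta,\qquad \sigma^2=\frac{\theta\xi}{gr^2},\qquad m_r=\tfrac12(r^2+\mu\theta^2),\qquad m_u=\frac{c^2\theta^2-\xi^2}{4g}.$$
In particular $2R_u=\xi/\theta-c$.

Differentiating the last condition in (2.4) along the surface gives
$$(\xi/\theta)^2h_r\big|_{r=R}-c^2h_r\big|_{r=0}=\mathcal F[h]. \tag{2.5}$$
Here $\mathcal F$ is a smooth function of $R$, of the surface values of $\theta,\xi,g,c,g_u$, and of $\int_0^R(c_u\phi_r-c_r\phi_u)$. In this expression
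$$g_u=Gg\int_0^r\phi_r\big((c\theta)_r-\xi/r\big),\qquad c_u=\frac1r\int_0^rg_u(1-Gr^2). \tag{2.6}$$

**Lemma 1 (continuation).** *Add smooth sources to the first and last equations of (2.4), small in $H^1_r$ and $C^1_u$ respectively. A smooth solution continues uniquely and smoothly as long as $h$ stays in a small $H^1$ neighbourhood of the static solution modulo constants. On bounded time intervals, its $H^k$ norm is bounded in terms of the $C^{k+1}$ norms of the data and sources.*

*Proof.* After rescaling to a fixed interval, this is a transport equation with inflow at $r=R$ and outflow at $r=0$. We check that the nonlocal terms fit the standard theory.

Averaging over $[0,r]$ is bounded on $C^k$ and $H^k$, and $\phi_r=r^{-2}\int_0^rrh_r$. Hence $g$ and $c$ have one more derivative than $h$, with tame bounds. Since $\xi=c\phi-c(0)h(0)-\int_0^r c_r\phi$, the inflow value $h(R)$ is a smooth function of $h(0)$ and of integral quantities. Differentiating this relation $k$ times bounds $|\partial_r^kh(R)|$ by $C(1+|\partial_r^kh(0)|+\|h\|_{H^k})$.

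Energy estimates with a rapidly decreasing weight in $r$ therefore close in $H^k$, $k\ge2$, with constants depending on the $C^1$ norm and lower Sobolev norms. For differences they close in $L^2$. This gives local existence by iteration, uniqueness, and continuation while the $C^1$ norm is bounded.

In an $H^1$ neighbourhood, $|\theta|\lesssim r^{1/2}$. So $c_r$, $rc_{rr}$ and $\mathcal F$ are bounded. The transport equation for $h_r$ and (2.5) then show that $\|h_r\|_\infty$ grows at most exponentially. ∎

Smooth solutions of (2.4) give smooth spacetimes. Indeed, in polar coordinates (2.1) determines their Taylor coefficients at $r=0$ recursively, and the odd ones vanish.

## 3. The linear frequencies

Let $x=\int_0^rdr/c_0$, and let a prime denote $d/dx$. Put
$$L=x(1),\qquad \Omega=\pi/L,\qquad P=2G(1-Gr^2)/\mu_0,\qquad \phi=t+\varphi,\qquad c=c_0e^{\eta}.$$
The linearised wave equation gives a potential $\chi=O(r^3)$ with $\chi_x=r^2(\varphi_t-\eta)$ and $\chi_t=r^2\varphi_x$. At nonzero frequency, (2.2) gives $\delta m=\mu_0\chi/c_0$ and $\eta_x=P\chi/r^2$. The first condition in (2.3) gives $\delta R=-c_0\chi$. Hence
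$$\chi_{tt}=r^2(r^{-2}\chi_x)_x+P\chi,\qquad \chi_x=G(1-M)\chi/c_0\quad\text{at }x=L.$$
For $\chi=e^{i\omega t}rY$ this is the Sturm–Liouville problem
$$-Y''+QY=\omega^2Y,\qquad Y'(L)=\mathsf bY(L), \tag{3.1}$$
where $Q=r(1/r)''-P$ and $\mathsf b=G(1-M)/c_0(1)-r'(L)$. Its eigenvalues $\omega_j^2$, $j\ge1$, are simple, and $\omega_j=j\pi$ at $G=0$. Set
$$\omega_0=0,\qquad \omega_{-j}=-\omega_j,\qquad \omega_j=\Omega(j+\delta_j).$$

**Lemma 2.** *For small $G$, all $|\delta_j|<1/10$. For $j\ne0$, $\delta_j$ is analytic in $G$ and not identically zero. Uniformly in $G$,*
$$\delta_j=\frac{\kappa_1}{j}+\frac{\kappa_3}{j^3}+O(j^{-4}),\qquad \kappa_1=-\frac{11G}{6\pi^2}+O(G^2),\qquad \kappa_3=-\frac{203\,G^2}{120\pi^4}+O(G^3).$$
*The coefficients $\kappa_1,\kappa_3$ are analytic, so $\kappa_3/\kappa_1$ is strictly monotone on $(0,G_0)$.*

*Proof.* The function $Q-2/x^2$ is even, analytic and $O(G)$. So $\psi''=Q\psi$ has an odd solution $\psi\sim1/x$ with no zero on $(0,L]$. Put $\varrho=-\psi'/\psi$. The regular solution of (3.1) is $\tilde Y'-\varrho\tilde Y$, where $\tilde Y$ is the odd solution for the smooth even potential $\varrho^2+\varrho'$.

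The ordinary WKB expansion of $\tilde Y$ therefore gives $Y=\mathsf A\cos\vartheta$ near $x=L$, with a phase whose coefficients are odd in $x$. The Riccati recursion yields
$$\vartheta=\omega x-\frac1{2\omega}\int^xQ+\frac1{8\omega^3}\int^x(Q''-Q^2)+O(\omega^{-5}),\qquad \frac{\mathsf A'}{\mathsf A}=\frac{Q'}{4\omega^2}+O(\omega^{-4}), \tag{3.2}$$
where $\int^x$ denotes the odd primitive. The boundary condition becomes $\omega L=j\pi+k_1/\omega+k_3/\omega^3+O(\omega^{-5})$, with
$$k_1=\tfrac12\int^LQ-\mathsf b,\qquad k_3=\tfrac18\int^LQ^2+\tfrac18Q'(L)-\tfrac12\mathsf bQ(L)+\tfrac13\mathsf b^3 .$$
Thus $\pi^2\kappa_1=k_1L$ and $\pi^4\kappa_3=k_3L^3-(k_1L)^2$.

In the following expansions we keep the leading power of $G$ in each coefficient. The static equations give
$$c_0=1-\tfrac16Gr^2-\tfrac7{120}G^2r^4+\cdots,\qquad \mu_0=1-\tfrac23Gr^2+\cdots,\qquad \frac{r'}r=\frac1x-\tfrac19Gx-\tfrac{77}{2025}G^2x^3+\cdots.$$
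Hence $Q=2/x^2+Q_0+Q_2x^2+O(G^3)$ and $\mathsf b=-1/L+\mathsf e$, with
$$Q_0=-\tfrac{19}9G,\qquad Q_2=\tfrac{484}{675}G^2,\qquad \mathsf e=\tfrac79G.$$
The terms of $k_3$ that are constant or linear in $(Q_0,\mathsf e)$ cancel identically. To leading order,
$$k_1=\tfrac12Q_0-\mathsf e=-\tfrac{11}6G,\qquad k_3=\tfrac54Q_2+\tfrac18Q_0^2-\tfrac12\mathsf eQ_0-\mathsf e^2=\tfrac{601}{360}G^2 .$$
This gives $\kappa_1$ and $\kappa_3$.

For fixed $j$ and to first order in $G$, we have $Y=\sin(kx)/(kx)-\cos kx$ with $k^2=\omega^2-Q_0$. This gives $\delta_j=-11G/(6\pi^2j)+O_j(G^2)$. The bound $|\delta_j|<1/10$ follows from the expansion for large $j$, and from continuity in $G$ for the remaining $j$. ∎

## 4. An algebraic model

Section 6 reduces the focusing coefficient to the following finite computation.

Let $\mathcal A=\mathbb C[z_1,\dots,z_4]/(z_1^2,\dots,z_4^2)$. Write its elements as $f=\sum f_Iz_I$, with $I\subset\{1,2,3,4\}$ and $z_I=\prod_{i\in I}z_i$. We call $f_{1234}$ the top coefficient. For $\alpha,\beta\in\mathbb R^4$, put $\alpha_I=\sum_{i\in I}\alpha_i$, define $\beta_I$ likewise, and set
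$$\partial z_I=i\alpha_Iz_I,\qquad |\partial|z_I=|\alpha_I|z_I,\qquad \partial_Tz_I=-i\beta_Iz_I.$$
For $\Xi\in\mathcal A$ without constant term, define composition with $X=\mathrm{id}+\Xi$ by $z_I\circ X=z_Ie^{i\alpha_I\Xi}$. Put $X'=1+\partial\Xi$. The usual chain rules hold.

Summing over ordered pairs of nonempty sets, define
$$\mathcal B(U)=\sum\mathsf B(\alpha_I,\alpha_{I'})U_IU_{I'}z_Iz_{I'},\qquad \mathsf B(a,b)=\frac12\Big(\frac{|bk|}{|a|}+\frac{|ak|}{|b|}+\frac{|ab|}{|k|}\Big),\quad k=a+b.$$
The model, for $U$ without constant term, is
$$\partial_T\partial U+U\partial^2U+\tfrac12(\partial U)^2-U=\nu\mathcal B(U),\qquad \partial_T\Xi=(U+\nu|\partial|^{-1}U)\circ X. \tag{4.1}$$
Applying $\partial$ to the first equation gives
$$\partial_T\Big[\big((\partial^2U-\tfrac12)\circ X\big)X'^2\Big]=\nu\,\big(\mathcal S(U)\circ X\big)X'^2, \tag{4.2}$$
where
$$\mathcal S(U)=\partial\mathcal B(U)+(|\partial|^{-1}U)\,\partial^3U+(\partial|\partial|^{-1}U)(2\partial^2U-1).$$

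Call $\alpha$ *admissible* if $\sum1/\alpha_i=0$ and $\alpha_I\neq0$ for all nonempty $I$. For admissible $\alpha$, take $\beta_i=1/\alpha_i$. Then $\alpha_I\beta_I\ne1$ for $|I|\ge2$, and $\beta_I\ne0$ for nonempty proper $I$.

So for $\nu=0$, the normalisation $U_{\{i\}}=-\alpha_i^{-2}$ determines $U$. It also determines $\Xi$ apart from its top coefficient. Define
$$\Gamma(\alpha)=\big[(\mathcal S(U)\circ X)X'^2\big]_{1234}.$$
This does not involve $\Xi_{1234}$. It is continuous and positively homogeneous on the admissible set.

For $q\in\mathbb R^4$ with distinct entries, put $a_i(q)=\prod_{j\ne i}(q_i-q_j)$. Then $\sum1/a_i=0$.

**Lemma 3.** *There is $q$ such that $a(q)$ is admissible and $\Gamma(a(q))\ne0$.*

*Proof.* **The solution for $\nu=0$.** The element
$$w=\sum_iz_i+\sum_{|I|=3}\frac{z_I}{\alpha_I\beta_I-1}$$
solves $\partial\partial_Tw=\sinh w$. Define $X'=e^w$ and $U\circ X=\partial_T\Xi$. Then $(\partial U)\circ X=\partial_Tw$. Also $U\circ X=\partial_T^2w+\frac12(\partial_Tw)^2$, as one checks by applying $\partial$. These identities say that $(U,\Xi)$ is the normalised solution of (4.1).

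**The source.** Summing now over unordered pairs,
$$i\mathcal S(U)=\sum\operatorname{sgn}(\alpha_I)U_Iz_I+\sum\mathsf s(\alpha_I,\alpha_{I'})U_IU_{I'}z_Iz_{I'}.$$
The symbol $\mathsf s$ is symmetric and odd, and
$$\mathsf s(a,b)=-3ab\quad(a,b>0),\qquad \mathsf s(a,b)=3ab+4b^2+2b^3/a\quad(a>-b>0). \tag{4.3}$$

**Reduction to three modes.** Take $q=(1,-1,0,-n)$ and $\alpha=a(q)/n$, and let $n\to\infty$. Then $(\alpha_1,\alpha_2,\alpha_3)\to(2,2,-1)$ and $\alpha_4\to-\infty$. For large $n$, $\alpha$ is admissible.

Split each element as $f=f^0+f^1$, where $f^1$ contains the factor $z_4$. The parts $f^0$ converge. The formula for $w$ gives $w^1=z_4+o(1)$, $\Xi^1=o(1)$ and $\partial_Tw^1=o(1)$. Hence $(\partial U^1)\circ X^0=o(1)$. Since $\partial(f\circ X^0)=(X^0)'\,(\partial f)\circ X^0$, the same holds with $U^1$ or $\partial^{-1}U^1$ in place of $\partial U^1$.

By (4.3), $\mathcal S(U)^1$ is a combination of these three elements with bounded coefficients. So $(\mathcal S(U)\circ X)^1=o(1)$. Since $(X'^2)^1=2z_4(X'^2)^0+o(1)$, we obtain
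$$\Gamma=2\big[(\mathcal S(U)\circ X)X'^2\big]_{123}+o(1).$$

**Evaluation at $(2,2,-1)$.** Put $z=z_1+z_2$ and $y=z_3$. Up to cubic terms, $w^0=z+y$ and $i\Xi^0=\frac12z-y+\frac18z^2+zy$. The recursion for $U$ is
$$(\alpha_I\beta_I-1)U_I=\sum(\alpha_{I'}^2+\alpha_{I'}\alpha_{I''}+\alpha_{I''}^2)U_{I'}U_{I''},$$
summed over unordered partitions $I=I'\sqcup I''$. With (4.3) it gives the following table.

| monomial $f$ | $z$ | $y$ | $z^2$ | $zy$ | $z^2y$ |
|---|---|---|---|---|---|
| coefficient of $f$ in $U$ | $-1/4$ | $-1$ | $1/8$ | $-1/2$ | $3/4$ |
| coefficient of $f$ in $i\mathcal S(U)$ | $-1/4$ | $1$ | $-1/4$ | $-5/4$ | $17/16$ |
| coefficient of $z^2y$ in $(f\circ X)X'^2$ | $2$ | $1$ | $-2$ | $5/2$ | $1$ |

The scalar product of the last two rows is $-17/16$. Since $z^2y=2z_1z_2z_3$, we conclude that $i\Gamma\to-17/4$. ∎

Perturbing this point, we fix once and for all a closed ball $\mathcal X\subset\mathbb R^4$ on which $\Gamma(a(q))\ne0$ and every nonempty signed sum $\sum_{i\in I}\pm a_i(q)$ is nonzero. The constant $G_0$ may depend on $\mathcal X$.

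## 5. A resonant approximate solution

Given integers $n_1,\dots,n_4$, write
$$\boldsymbol\omega=(\omega_{n_i}),\qquad \boldsymbol\delta=(\delta_{n_i}),\qquad \mathbf 1=(1,1,1,1),\qquad n_*=\sum n_i.$$
For $l\in\mathbb Z^4$ let $|l|=\sum|l_i|$. The indices $0,\pm n_i$ are called *tangential*, and all other integers *normal*.

**Lemma 4.** *Let $N_0\ge5$. Every open subinterval of $(0,G_0)$ contains a compact interval $\mathcal G$ with the following property. There are $q\in\mathcal X$, a sequence $N\to\infty$, and even integers $n_i=Na_i(q)+o(N)$, such that $\mathbf 1\cdot\boldsymbol\delta$ has opposite signs at the two ends of $\mathcal G$. Moreover, for all $G\in\mathcal G$:*

- **(R1)** *$l\cdot\boldsymbol\omega\notin\Omega\mathbb Z$ if $|l|\le N_0$ and $l\notin\mathbb Z\mathbf 1$.*
- **(R2)** *$l\cdot\boldsymbol\omega\ne\omega_j$ if $2\le|l|\le N_0$ and $j\in\mathbb Z$.*
- **(R3)** *$l\cdot\boldsymbol\omega\ne\omega_j+\omega_k$ if $j,k$ are normal, $1\le|l|\le4$ and $l\ne\pm\mathbf 1$. At zeros of $\mathbf 1\cdot\boldsymbol\delta$ this also holds for $l=\pm\mathbf 1$.*

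*Proof.* By Lemma 2, we can choose $\mathcal G$ so that $|\delta_j|\asymp1/|j|$ on it for all $j\ne0$. Put
$$\Sigma_l=\sum l_ia_i,\qquad \Sigma^-_l=\sum l_i/a_i,\qquad \Delta_l=\Sigma_l^2-4\Sigma_l/\Sigma_l^-.$$

**Choice of $q$.** As rational functions of $q$, these have four properties.

(a) $\Sigma_l\not\equiv0$ for $l\ne0$. To see this, set three of the $q_i$ equal.

(b) $\Sigma_l^-\not\equiv0$ for $l\notin\mathbb Z\mathbf 1$. The residue at $q_i=q_j$ is a nonzero multiple of $l_i-l_j$.

(c) $\Sigma_l\Sigma_l^-\not\equiv1$ for $|l|\ge2$. Suppose otherwise, with say $l_4\ne0$. Letting $q_4\to\infty$ forces $l_1=l_2=l_3$. Then $\Sigma_l=a_4/(l_4-l_1)$, and (a) gives $|l|=1$.

(d) $\Delta_l$ is not a square in $\mathbb Q(q)$ if $|l|\in\{1,3,4\}$ and $l\ne\pm\mathbf 1$.

To prove (d), note that at $q=(A,-A,B,-B)$ the vector $a$ is proportional to $(A,-A,-B,B)$. Remove the common factor and set $A=B=1$. Up to a permutation of $l$, this specialises $\Delta_l$ to $e^2-4$, where $e=l_1-l_2-l_3+l_4$. If $|l|$ is odd, the value is $-3$ or $5$. If $|l|=4$ and at most two entries have each sign, we can arrange $e=4$, which gives $12$.

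Up to sign and order, the remaining cases are $(2,1,1,0)$ and $(1,1,1,-1)$. For these use $q=(1,2,0,7)$, where $a=2(3,-5,-7,105)$. Then $\Delta_l/4$ equals $1872/17$ and $-114\cdot96$ respectively. None of these numbers is a rational square, which proves (d).

By Hilbert's irreducibility theorem [S, Ch. 3], finitely many nonsquares in $\mathbb Q(q)$ simultaneously take nonsquare values on a set of rational points that is dense in $\mathbb R^4$. So we can fix a rational $q\in\mathcal X$ at which the pointwise versions of (a)–(d) hold for $|l|\le N_0$.

**Choice of the modes.** Set $n_i=a_i(N+N'q_i)$. Here $N,N'$ are multiples of a fixed integer that makes every $n_i$ an even integer. Partial fractions give
$$\sum_i\frac1{n_i}=-\frac{N'^3}{\prod_i(N+N'q_i)}.$$
If $N'^3/N\to\varkappa$, then Lemma 2 gives
$$\mathbf 1\cdot\boldsymbol\delta=\kappa_1N^{-3}\Big(-\varkappa+\frac{\kappa_3}{\kappa_1}\sum a_i^{-3}+o(1)\Big).$$
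We have $\sum a_i^{-3}=-3\prod_{i<j\le3}(a_i^{-1}+a_j^{-1})\ne0$, and $\kappa_3/\kappa_1$ is strictly monotone. So a suitable $\varkappa\ne0$ gives the sign change.

For large $|N'|$ with the sign of $\varkappa$, we choose $N$ within $|N'|$ of $N'^3/\varkappa$. For each $l$ in (d) with $\Delta_l(a)>0$,
$$\sqrt{\Delta_l(n)}=N\sqrt{\Delta_l(a)}+c_lN'+o(1),$$
where $c_l$ is a constant and $\sqrt{\Delta_l(a)}$ is irrational. Equidistribution of an irrational rotation is uniform in the starting point. We can therefore choose $N$ so that all these numbers stay a fixed distance from $\mathbb Z$.

**Nonresonance.** Property (R1) follows from (b). An equality in (R2) would force $j=l\cdot n$ and $\delta_j=l\cdot\boldsymbol\delta$. In the limit this gives $\Sigma_l\Sigma_l^-=1$, contrary to (c).

An equality in (R3) forces $j+k=l\cdot n$ and $\delta_j+\delta_k=l\cdot\boldsymbol\delta=O(1/N)$. By (a), one of $|j|,|k|$ is $\gtrsim N$, and hence so is the other.

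If $l=\pm\mathbf 1$ and $\mathbf 1\cdot\boldsymbol\delta=0$, then $\delta_j=\delta_{-k}$. Lemma 2 gives $j=-k$, a contradiction.

For the other $l$, we have $1/j+1/k=\sum l_i/n_i+O(N^{-3})$, and so
$$(j-k)^2=\Delta_l(n)+O(1).$$
For $|l|\in\{1,3,4\}$ this is excluded by the sign of $\Delta_l$ or by the choice of $N$. For $|l|=2$ with two different modes, it forces $j,k$ to be tangential. If $l$ has a single entry $\pm2$, it gives $j,k=\pm(n_i+e),\pm(n_i-e)$ with $e$ bounded. Then
$$0=\delta_{n_i+e}+\delta_{n_i-e}-2\delta_{n_i}=2\kappa_1e^2n_i^{-3}+O(N^{-4}),$$
so $e=0$ and $j,k$ are again tangential. ∎

Let $\zeta\in\mathbb C^4$ and $\zeta^*=\zeta_1\zeta_2\zeta_3\zeta_4$. The *charge* of a monomial $\zeta^e\bar\zeta^{e'}$ is $e-e'\in\mathbb Z^4$. Let $\mathfrak J$ be the ideal generated by $\zeta^*$, $\bar\zeta^*$ and all monomials of degree five.

**Lemma 5.** *For $G\in\mathcal G$, the problem (2.1), (2.3) has a real solution modulo $O(|\zeta|^{N_0+1})$ of the form*
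$$\phi=\psi+\Phi(\zeta,r),\qquad \dot\psi=\varpi(\zeta),\qquad \dot\zeta_i=i\hat\omega_{n_i}(\zeta)\zeta_i.$$
*Here $\Phi,g,c,R$ are polynomials in $(\zeta,\bar\zeta)$ whose coefficients are smooth for $0\le r\le2$ and continuous in $G$. The linear terms are the modes $n_i$. The polynomials $\varpi$ and $\hat\omega_{n_i}$ are real and of charge zero, with constant terms $1$ and $\omega_{n_i}$.*

*For each normal $j$, the mode $j$ extends, modulo $\mathfrak J$, to a solution $e^{i\hat\omega_j(\zeta)t}\Phi_j(\zeta,r)$ of the linearised problem. The polynomial $\hat\omega_j$ is real and of charge zero.*

*Proof.* We argue by induction on the degree. A monomial of charge $l$ leads to the inhomogeneous linearised static problem at frequency $\omega=l\cdot\boldsymbol\omega$.

Integrated from the centre, the interior equations form a Volterra system. It has a unique smooth even solution for each value of $\varphi(0)$. The mass condition then determines the coefficient of $R$. The pressure condition becomes one scalar equation, in which the coefficient of $\varphi(0)$ is some function $\mathcal D(\omega)$.

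By Section 3, $\mathcal D(\omega)$ is a nonzero multiple of $\omega$ times the characteristic function of (3.1). So its zeros are the $\omega_j$, $j\in\mathbb Z$, and they are simple.

If $|l|\ge2$, the scalar equation is solvable by (R2). If $|l|\le1$, we take $\varphi(0)=0$ and adjust the corresponding coefficient of $\varpi$ or $\hat\omega_{n_i}$. That coefficient enters the scalar equation through $\mathcal D'(\omega)\ne0$.

The equations are invariant under $(t,\phi)\mapsto(-t,-\phi)$. We can therefore take the coefficients of $\Phi$ imaginary and those of $g,c,R$ real. The frequency corrections are then real.

The same induction constructs $\Phi_j$. By (R2) and (R3), $\omega_j+l\cdot\boldsymbol\omega$ is not a zero of $\mathcal D$ for any nonzero charge $l$ that occurs modulo $\mathfrak J$. ∎

We transfer these solutions to Bondi coordinates by integrating the outgoing rays $dt/dr=1/c$. This gives $h^a=\psi+H(\zeta,r)$ on $0\le r\le2$, where $(\psi,\zeta)$ now evolve in $u$. Define $R^a(\zeta)$ by $m=M$. Then $h^a$ solves (2.4) up to smooth residuals of size $O(|\zeta|^{N_0+1})$.

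**Lemma 6.** *There are diffeomorphisms $y\mapsto\mathsf r(\zeta,y)$ from $[0,2\pi]$ onto $[0,R^a]$, smooth in $\zeta$, such that*
$$(\tfrac12c^a+\partial_u\mathsf r)/\mathsf r_y=b(\zeta,y)+O(|\zeta|^{N_0+1}).$$
*Here $b$ is a real trigonometric polynomial in $y$ with mean $b_0(\zeta)$, and*
$$b=b_0(\zeta)+2\operatorname{Re}(\Lambda\zeta^*e^{in_*y})+O(|\zeta|^5),\qquad b_0(0)=\Omega.$$
*No nonzero multiple of $\mathbf 1$ occurs as a charge in $b_0$. All coefficients are continuous in $G$.*

*Proof.* Write $2\Omega\,x(\mathsf r)=y+\Upsilon(\zeta,y)$. A monomial of charge $l$ gives an equation
$$(il\cdot\boldsymbol\omega-\Omega\partial_y)\Upsilon_l=b_le^{iky}+\text{known terms},$$
with $\Upsilon_l$ prescribed at both ends. Take $k=l\cdot n$ if $l\in\mathbb Z\mathbf 1$, and $k=0$ otherwise. The equation determines $\Upsilon_l$ and the constant $b_l$ uniquely, provided $k-l\cdot\boldsymbol\omega/\Omega$ is not a nonzero integer. This holds by (R1) and because $l\cdot\boldsymbol\delta$ is small. A final correction of order $N_0+1$ makes the endpoint exact. ∎

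## 6. The focusing coefficient is nonzero

**Proposition 7.** *If $G_0$ is small and $N$ is large, then $\Lambda\ne0$ at every zero of $\mathbf 1\cdot\boldsymbol\delta$ in $\mathcal G$. The bound on $G_0$ does not depend on $N_0$.*

*Proof.* Work at such a zero, and put
$$K=\Omega N,\qquad \gamma=-2\pi\Omega\kappa_1\asymp G,\qquad \alpha_i=\frac{\omega_{n_i}}K,\qquad \beta_i=-\frac{2\pi K\delta_{n_i}}\gamma,\qquad \nu_0=\frac{\pi G}{2c_0(0)},\qquad \nu=\frac{\nu_0}K.$$
Then $\alpha\to a(q)$, $\beta_i=1/\alpha_i+O'(K^{-2})$, and $\sum\beta_i=0$. In this proof, constants in $O(\cdot)$ depend only on $\mathcal X$. Constants in $O'(\cdot)$ may also depend on $\mathcal G$, and $o(\cdot)$ refers to $N\to\infty$.

In the polar solution of Lemma 5, set $\bar\zeta=0$ and $\zeta_i^2=0$. Let $z_i$ be a constant multiple of $\zeta_i$. We obtain an exact solution with values in $\mathcal A$, on which $\partial_t=K\partial$. Since the $n_i$ are even, translation in time by $L$ acts as $\exp(\gamma\partial_T/2K)$.

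Reparametrise time so that $\eta=0$ at $x=L$. Write the surface as $x=L+v/2$, and put $v=\gamma K^{-2}U$. Eigenmodes have $\chi(L)\ne0$, so we may scale the $z_i$ to get $U_{\{i\}}=-\alpha_i^{-2}$.

We will show that $\Lambda=0$ implies that both equations (4.1) hold with errors $\nu(O(G)+o(1))$.

**Step 1: the interior.** Let $\Delta=r^{-2}\partial_xr^2\partial_x$. By (2.2),
$$\eta_x=\frac{c_0(1-Gr^2)}{r\mu_0}\big(e^{2Gr\mathsf j/c_0}-1\big)=P\mathsf j+O(r\mathsf j^2),\qquad \mathsf j=\partial_t^{-1}\big((1+\varphi_t)\varphi_x\big).$$
Split $\eta=\eta^{\rm l}+\eta^{\rm n}$, where $\eta^{\rm l}=-\int_x^LP\,\partial_t^{-1}\varphi_x$ is the linear part. The wave equation is
$$\varphi_{tt}-\Delta\varphi-\eta^{\rm l}_t=\mathcal Q,\qquad \mathcal Q=\eta^{\rm n}_t+(1-e^{-2\eta})(\varphi_{tt}-\eta_t)+e^{-2\eta}\eta_t\varphi_t+\eta_x\varphi_x. \tag{6.1}$$

Put $k_I=K\alpha_I$ and $x_K=|x|+1/K$. In Steps 1–3 we prove by induction on $|I|$ that
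$$r\varphi_I=A_I\sin k_Ix+O'(K^{-3}),\qquad v_I=2iA_I+O'(K^{-3}),\qquad A_I=O(GK^{-2}). \tag{6.2}$$
The first remainder is smooth and odd, and each $x$-derivative of it costs a factor $K$.

Assume (6.2) for the proper subsets of $I$. These are the only coefficients that enter the nonlinear terms at $z_I$. For them $\varphi=O(GK^{-2}/x_K)$. Also $\varphi(L)=O'(K^{-3})$, because $\sin k_{I'}L=O'(1/K)$. Integration by parts gives
$$\eta^{\rm l}=P\,\partial_t^{-1}\varphi+O'(K^{-4}),\qquad \eta^{\rm n}=O(G^3K^{-4}x_K^{-2})+O'(K^{-4}x_K^{-1}). \tag{6.3}$$
The first bound uses the smoothness of $P'/r$. The second uses $\eta^{\rm n}_x=P\,\partial_t^{-1}(\varphi_t\varphi_x)+O'(K^{-4}/x_K)$, and the fact that all signed sums of the frequencies have size $\asymp K$. The second bound also holds at $z_I$. Hence $\mathcal Q_I=O'(K^{-3}x_K^{-2})$.

Let $k=k_I$ and $\Psi=r\varphi_I$. Then (6.1) reads
$$\Psi''+k^2\Psi=\Big(\frac{r''}r-P\Big)\Psi+r\Big(P(L)\Psi(L)-\int_x^L\frac{P'}r\Psi\Big)-r\mathcal Q_I.$$
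The operator acting on $\Psi$ on the right is bounded on each $C^j$, uniformly in $K$. With $A_I=\Psi'(0)/k$, variation of constants gives
$$\Psi=A_I\sin kx+O'(|A_I|/K+K^{-3}). \tag{6.4}$$
In the same way, the homogeneous equation has a regular solution $e$ with $re=\sin kx+O'(1/K)$.

**Step 2: the interaction at the centre.** Differentiate (6.1) in $x$, multiply by $r^2e'$ and integrate. This gives
$$\mathcal W:=(e'\varphi_I-e\varphi_I')(L)=k^{-2}\Big(\int_0^Lr^2e'\mathcal Q_I'-e'\mathcal Q_I\big|_{x=L}\Big)=-k^{-2}\int_0^Lr^2(\Delta e)\,\mathcal Q_I .$$
We use the first integral for the term $\eta_t^{\rm n}$, which vanishes at $L$, and the second for the other terms.

Put $f_a=\sin(ax)/r$. By (6.2) and (6.3), an ordered partition $I=I'\sqcup I''$ with frequencies $a,b$ contributes $A_{I'}A_{I''}$ times
$$\int_0^Lr^2P\Big[\frac{ia}{k^2}f_af_b'f_k'+\Big(\frac{2ib^2}a+ib\Big)f_af_bf_k+\frac1{ia}f_a'f_b'f_k\Big]dx. \tag{6.5}$$
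The total error is $O(G^4K^{-3})+O'(K^{-4}\log K)$. Its first part comes from inserting the first bound for $\eta^{\rm n}$ into $2\eta\varphi_{tt}+\eta_t\varphi_t+\eta_x\varphi_x$, using $\int x_K^{-2}=O(K)$.

We have $\Delta f_a=-(a^2+r''/r)f_a$ and $k=a+b$. Let $\mathcal I=\int_0^Lr^2Pf_af_bf_k$. Integration by parts gives
$$\int_0^L r^2Pf_af_b'f_k'=bk\,\mathcal I+O'(K),\qquad \int_0^L r^2Pf_a'f_b'f_k=-ab\,\mathcal I+O'(K).$$
Also $4\sin ax\sin bx\sin kx=\sin2ax+\sin2bx-\sin2kx$. Dirichlet's integral therefore gives
$$\mathcal I=\tfrac12\nu_0\operatorname{sgn}(abk)+o(1).$$
So (6.5) equals $i\mathcal I\,(2bk/a+ab/k)+O'(1)$. Symmetrising in $a,b$ and using (6.2), we get
$$i\mathcal W=\tfrac14\nu_0K\,\mathcal B(v)_I+O(G^4K^{-3})+o(K^{-3}).$$

Since $\eta(L)=0$, the homogeneous solution satisfies $ke/e'=-\chi'/(k\chi)$ at $L$. By (3.2), this equals
$$\pi\sum_{i\in I}\delta_{n_i}+\frac{\mathrm{const}}k+O'(K^{-3}).$$
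Moreover $e'(L)=k(1+O'(1/K))$. Multiplying $\mathcal W$ by $2ik/e'(L)$, we obtain the $z_I$ coefficient of
$$2\varphi_t=\Big(\frac\gamma K\partial_T+C_1\partial_t^{-1}+O'(K^{-3})\Big)\varphi_x+\tfrac12\nu_0K\mathcal B(v)+O(G^4K^{-3})+o(K^{-3})\qquad\text{at }x=L. \tag{6.6}$$
The constant $C_1$, like $C_2$ and $C_3$ below, depends only on $G$.

**Step 3: the surface.** At $x=L+v/2$ the boundary conditions are
$$\tfrac12v_t=-\frac{e^{2\eta}\varphi_x}{1+\varphi_t},\qquad e^{-2\eta}(1+\varphi_t)^2-\varphi_x^2=\frac{c_0(R)^2}{1-2GM/R}.$$
At $x=L$, the coefficients already controlled satisfy $\varphi_t=O'(K^{-2})$ and $\varphi_x,\varphi_{xx}=O'(K^{-1})$. Taylor expansion about $L$ gives
$$\varphi_x=-\tfrac12v_t+O'(K^{-3}),\qquad 2\varphi_t=\tfrac12vv_{tt}+\tfrac14v_t^2+C_2v+O'(K^{-4})\qquad\text{at }x=L.$$
Insert these in (6.6) and rescale. At $z_I$ we obtain
$$\partial_T\partial U+U\partial^2U+\tfrac12(\partial U)^2-C_3U=\nu\mathcal B(U)+\nu\big(O(G)+o(1)\big)+O'(K^{-2}|U_I|). \tag{6.7}$$

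The case $|I|=1$ shows that $C_3=1+O'(K^{-2})$. For $|I|\ge2$, the divisor $\alpha_I\beta_I-1$ stays away from zero. So $U_I$ converges to its value in the $\nu=0$ model at $a(q)$. Together with (6.4) and the formula for $\varphi_x(L)$, this proves (6.2) for $I$ and completes the induction.

**Step 4: the rays.** Consider a ray that leaves the surface at time $t_-$ and returns at time $t_+$. Extend $\eta$ evenly in $x$. The ray then solves $dt=-e^{-\eta}dx$, so
$$t_+-t_-=2L+\tfrac12\big(v(t_-)+v(t_+)\big)-\int_{-L}^L\eta(t_-+L-x,x)\,dx+o(K^{-3}).$$
We have $\int_{-L}^LPe^{-iax}f_a\,dx=2\nu_0\operatorname{sgn}a+o(1)$. So (6.2) and (6.3) give
$$t_+-t_-=2L+\tfrac12\big(v(t_-)+v(t_+)\big)+\nu\,(|\partial|^{-1}v)(t_-+L)+O(G^3K^{-3})+o(K^{-3}). \tag{6.8}$$

Suppose now that $\Lambda=0$. Then $b=b_0$ in $\mathcal A$. The Bondi time $u$ is constant on outgoing rays. So the return map is translation by $2L$ in the parameter $\Omega^{-1}\int b_0\,du$.

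Thus the surface has a parametrisation $t(\varsigma)=\varsigma+\Xi(\varsigma)/K$, with $\Xi\in\mathcal A$, for which $t_\pm=t(\varsigma\pm L)$. In this parametrisation,
$$t_+-t_--2L=\frac2K\sinh\Big(\frac{\gamma\partial_T}{2K}\Big)\Xi,\qquad \tfrac12\big(v(t_-)+v(t_+)\big)=\cosh\Big(\frac{\gamma\partial_T}{2K}\Big)(v\circ X).$$
The top coefficient of $\Xi$ does not appear in these formulas, and we set it to zero. By (6.8) and induction, the other coefficients converge to those of the $\nu=0$ model. Then (6.8) is the second equation of (4.1), with error $\nu(O(G)+o(1))$.

**Step 5: conclusion.** By (6.7) and Step 4, the identity (4.2) holds with error $\nu(O(G)+o(1))$. The top coefficient of its left side is zero, because $\sum\beta_i=0$. Hence
$$\Gamma(a(q))=O(G)+o(1).$$
But $|\Gamma|$ has a positive lower bound on $\mathcal X$. This is a contradiction for small $G_0$ and large $N$. ∎

## 7. The exact solution

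Fix $s$, and put $N_1=130(s+10)$ and $N_0=N_1+66$. Choose $\mathcal G$ as close to $4\pi R_*^2$ as we like. Fix modes as in Lemma 4 and Proposition 7. From now on only the amplitude $\epsilon$ tends to zero, and constants may depend on all the earlier choices.

### Tuning the star

Take $\zeta_i=\epsilon e^{i\hat\omega_{n_i}u}$. Let $\bar b_0$ be the charge-zero part of $b_0$. At $\epsilon=0$, the quantity $\sum\hat\omega_{n_i}-n_*\bar b_0$ equals $\Omega\,\mathbf 1\cdot\boldsymbol\delta$. For small $\epsilon$ it therefore vanishes at some $G(\epsilon)\in\mathcal G$, and we use this value of $G$. Along a sequence $\epsilon\to0$, $G(\epsilon)$ converges to a zero of $\mathbf 1\cdot\boldsymbol\delta$. Hence $|\Lambda|$ is bounded below.

Define a new time by $d\tau=b_0\,du$, with $\tau=0$ at $u=0$. By (R1), $\tau=\bar b_0u+O(\epsilon)$. From now on we write $b$ for $b/b_0$. With a suitable constant phase,
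$$b=1+\frac\lambda{n_*}\sin\Theta+O(\epsilon^5),\qquad \Theta=n_*(\tau+y)+\mathrm{const},\qquad 0<\lambda\asymp\epsilon^4. \tag{7.1}$$
The remainder bound also holds for $y$-derivatives. Define $T$ and $d$ by
$$e^{2\lambda T}=\epsilon^{-N_1-1},\qquad d=\epsilon^{N_1+65}.$$
Thus $T\asymp\epsilon^{-4}\log(1/\epsilon)$.

### Preparing the data

We prepare the data by forcing the equations, which makes all compatibility conditions automatic.

For $\tau\le-1$ let $h=h^a$. This solves (2.4) with its own residuals as sources. Switch those sources off smoothly during $-1<\tau<0$.

During the same interval we insert a seed. Let $y_0(\tau)$ solve $\dot y_0=-b$, starting at $\tau=-1$ from a point of $[3,5]$ where $\Theta\in2\pi\mathbb Z$. Choose $\chi_1\in C_c^\infty(-1,0)$ with integral $1$, and $\chi_2\in C_c^\infty(\mathbb R)$ with $\chi_2'=1$ near $0$. Add to $h_\tau$ the source whose value at $r=\mathsf r(\zeta,y)$ is
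$$\mathsf r_y^{-1}\,\epsilon^{N_1+130}\,\chi_1(\tau)\,\chi_2\big(\epsilon^{-130}(y-y_0(\tau))\big).$$
This source is $O(d)$ in $H^1$ and bounded in $C^{s+10}$.

Let $h$ be the solution given by Lemma 1. For $\tau\ge0$ it solves (2.4) exactly.

### The equation for the difference

Put $\tilde h=h-h^a$, and use a tilde for other differences at fixed $r$. Define
$$W(\tau,y)=\mathsf r_y\,\tilde h\big(u,\tfrac R{R^a}\mathsf r\big),\qquad E(\tau)=d+\sup_{\tau'\le\tau}\|W(\tau')\|_{H^1}.$$
We work on $-1\le\tau\le T+20$ under the bootstrap assumption
$$E\le\epsilon^{100}. \tag{7.2}$$

**Lemma 8.** *There are a linear operator $\mathcal K$ and a linear functional $\ell$, depending smoothly on $\zeta$, such that*
$$W_\tau=(bW)_y+\mathcal KW+\tilde bW_y+f+f^{\rm seed},\qquad [bW]_0^{2\pi}=\ell(W)+O(E^2+d). \tag{7.3}$$
*Here $f^{\rm seed}$ is the seed in these coordinates, and*
$$\|\mathcal KW\|_{W^{1,\infty}}\lesssim\|W\|_\infty,\qquad \|\tilde b\|_{W^{1,\infty}}\lesssim E,\qquad \|f\|_{W^{1,\mathsf p}}\lesssim E\|W\|_{W^{1,\mathsf p}}+d\quad(\mathsf p=2,\infty).$$
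*Moreover*
$$W_y(2\pi)=(1+O(E))\,W_y(0)+O\big(\|W\|_{C^{1/4}}+E^2+d\big). \tag{7.4}$$

*Proof.* **Interior.** The linearisation of (2.4) is
$$2\,\delta h_u=(c\,\delta h)_r+h_r\,\delta c+\phi_r\big((1-Gr^2)\delta g-\delta c\big)-\frac{c_r}r\int_0^r\delta h, \tag{7.5}$$
where
$$\delta g=2Gg\int_0^r\phi_r(\delta h-\delta\phi),\qquad \delta c=\frac1r\int_0^r(1-Gr^2)\,\delta g.$$
At $h^a$ all coefficients are smooth, including $c_r/r$. By Lemma 6, the first term of (7.5) and the motion of the coordinates give $(bW)_y$. The other terms define $\mathcal K$, and they gain one derivative.

For the nonlinear terms we use $|\tilde\theta|\lesssim r^{1/2}E$ and Hardy's inequality $\|\tilde\phi_r\|_{L^{\mathsf p}}\lesssim\|\tilde h_r\|_{L^{\mathsf p}}$. They show that $\tilde g$, $\tilde c$ and $r\tilde c_r$ equal their linear parts up to $O(\|W\|_{H^1}^2)$ in $W^{1,\infty}$.

The remaining products are $\tilde c\,\tilde h_r$ and $\tilde c_r\tilde\theta$. The first goes into $\tilde bW_y$. The second has derivative $r\tilde c_{rr}\tilde\phi_r+\tilde c_r\tilde\theta_r$ and goes into $f$. The mass condition and its time derivative show that $R/R^a-1$ and its time derivative are $O(E)$. So the rescaling by $R/R^a$ contributes terms of the same two types.

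**Boundary.** In the linearisation of $\theta\xi=gr^2$, point values of $\delta h$ occur only in the combination
$$\xi\,\delta h(R)-\theta\,c(0)\,\delta h(0).$$
The inflow speed is $\xi/2\theta$ and the outflow speed is $c(0)/2$. So this combination is a nonzero multiple of $[bW]_0^{2\pi}$. All other terms, including $\delta R=-\delta m/m_r$, are integrals of $\delta h$. They define $\ell$.

For (7.4), subtract the identities (2.5) for $h$ and $h^a$. The sources contribute $O(d(1+|W_y(2\pi)|))$. In (2.6), the terms that are quadratic in the difference are $O(E^2)$ by Hardy's inequality. The linear terms are $O(\|W\|_\infty)$ after integration by parts, with one exception. The exception is $\int\phi^a_r\,\tilde\xi/r$, which is $O(\|W\|_{C^{1/4}})$. Hence
$$|\mathcal F[h]-\mathcal F[h^a]|\lesssim\|W\|_{C^{1/4}}+E^2.$$
Up to $O(d)$, the two endpoint values of $\mathsf r_y$ are proportional to the two speeds. This gives (7.4). ∎

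## 8. A weak norm does not grow

Let $w_j$ be the Fourier coefficients of $W$ on $[0,2\pi]$, and let $\langle j\rangle=\max(1,|j|)$. Then $|w_j|\lesssim E/\langle j\rangle$. Put
$$J=\epsilon^{-400},\qquad \|w\|_*^2=\sum_{|j|\le J}\frac{|w_j|^2}{\langle j\rangle}.$$
This is a truncated wave action. Compression of rays leaves it almost unchanged.

**Proposition 9.** *Under (7.2), $\ \|w\|_*\lesssim\epsilon^{-16}(d+\epsilon^{100}E)$.*

*Proof.* By (7.3),
$$\dot w=i(\mathsf D+\mathcal T+B)w+F,\qquad \|F\|_{\ell^\infty}\lesssim E^2+d. \tag{8.1}$$
Here $\mathsf D=\operatorname{diag}(j)$. The matrix $\mathcal T_{jk}=j\,\widehat{(b-1)}(j-k)$ is banded and vanishes to fourth order at $\zeta=0$. With $e_k=e^{iky}$,
$$iB_{jk}=\widehat{\mathcal Ke_k}(j)+\ell(e_k)/2\pi .$$

For $0<\iota\le1/4$ define two Banach spaces of matrices by the bounds
$$\mathcal M_\iota:\ |B_{jk}|\lesssim\langle k\rangle^{\iota-1},\qquad\qquad \mathcal C_\iota:\ |C_{jk}|\lesssim\langle k\rangle^{\iota-1}\langle j-k\rangle^{-1}.$$
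The estimate $\sum_m\langle m\rangle^{\iota-1}\langle m-k\rangle^{-1}\lesssim\langle k\rangle^{\iota-1}\log(2+|k|)$ gives
$$\mathcal C_{1/4}\mathcal C_\iota\subset\mathcal C_\iota,\qquad \mathcal C_{1/4}\mathcal M_\iota\subset\mathcal M_\iota,\qquad |(BC)_{jk}|\lesssim\langle k\rangle^{2\iota-2}\log(2+|k|). \tag{8.2}$$
Matrices in $\mathcal C_\iota$ preserve both $\ell^\infty$ and the space of sequences of size $O(1/\langle j\rangle)$. The conjugations below therefore preserve our bounds on $w$ and $F$, and all the sums converge absolutely.

**Step 1: the structure of $B$.** The primitive $(e_k-1)/ik$ of $e_k$ is $O(\min(y,1/|k|))$. Inserting this in (7.5), and integrating by parts in $\delta g$, gives for $|k|\ge2$
$$\mathcal Ke_k=k^{-1}f_0\,e_k+f_k,\qquad \|f_k\|_{W^{1,1}}\lesssim|k|^{-1}\log|k|,$$
with $f_0$ smooth and independent of $k$.

The functional $\ell$ is built from integrals, averages over $[0,y]$ and smooth multipliers. So it has a kernel satisfying $|(y\partial_y)^n\ell(y)|\lesssim y^{-\iota}$ for all $n$ and all $\iota>0$. Split the integral at $y=1/|k|$ and integrate by parts. Since $e^{iy}-1$ vanishes at both ends, this gives
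$$|\ell(e_k)|\lesssim\langle k\rangle^{\iota-1},\qquad |\ell(e_{k+1})-\ell(e_k)|\lesssim\langle k\rangle^{\iota-2}.$$
The same bounds hold for $\zeta$-derivatives. So for every $\iota$, the matrix $B$ is smooth in $\zeta$ with values in $\mathcal M_\iota$, and
$$|B_{j+1,k+1}-B_{jk}|\lesssim\langle k\rangle^{\iota-2}\qquad\text{for }|j|\ge|k|/4. \tag{8.3}$$

At $\zeta=0$ and $G=0$, the linear problem is $W_\tau=W_y$ with periodic boundary conditions. Hence $B^0=B|_{\zeta=0}$ is $O(G)$ in $\mathcal M_{1/4}$, with an absolute constant.

**Step 2: diagonalising the static problem.** For small $G_0$, the equations
$$(k-j+\tilde\delta_k)C^0_{jk}=(B^0+B^0C^0)_{jk}\quad(j\ne k),\qquad C^0_{kk}=0,\qquad \tilde\delta_k=(B^0+B^0C^0)_{kk}$$
have a small solution $C^0\in\mathcal C_{1/4}$ by contraction. By (8.2), both $C^0$ and $(1+C^0)^{-1}-1$ lie in every $\mathcal C_\iota$.

The matrix $1+C^0$ conjugates $\mathsf D+B^0$ to $\mathsf D_0=\operatorname{diag}(k+\tilde\delta_k)$. The modes of Section 3 are eigenvectors, so $\tilde\delta_k=\delta_k$.

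By (8.2), $C^0_{jk}=B^0_{jk}/(k-j)+O(\langle k\rangle^{\iota-2})$ for $j\neq k$ and every $\iota$. The commutator of the band $j\,\mathbb 1_{j-k=n}$ with a matrix $C$ has entries
$$(j-k-n)\,C_{j-n,k}+(k+n)\,(C_{j-n,k}-C_{j,k+n}). \tag{8.4}$$
For $C=C^0$, use (8.3) when $|j-k|\le|k|/2$ and the $\mathcal C_\iota$ bound otherwise. This shows that $[\mathcal T,C^0]\in\mathcal M_\iota$.

After conjugation, (8.1) therefore has the same form, with $\mathsf D_0$ in place of $\mathsf D$ and with $B=0$ at $\zeta=0$. We now fix $\iota=10^{-3}$.

**Step 3: removing the tangential modes.** Differentiate $h^a$ with respect to $(\psi,\zeta,\bar\zeta)$. In the present coordinates this gives a linear map $Z(\zeta)$ from $\mathbb C^9$ to sequences of size $O(1/\langle j\rangle)$. The map $Z(0)$ is an isomorphism onto the tangential coordinates.

Let $\dot{\mathsf m}=\mathsf L\mathsf m$ be the linearised evolution of $(\psi,\zeta,\bar\zeta)$. For its solutions, $Z\mathsf m$ solves the homogeneous equation (8.1) up to $O(\epsilon^{N_0}|\mathsf m|)$ in $\ell^\infty$.

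Write the unknown as $w^\perp+Z\mathsf m$, with $w^\perp$ supported on normal indices. The projection onto the normal indices along the range of $Z$ differs from the coordinate projection by an element of $\mathcal C_\iota$ with nine nonzero columns. So $w^\perp$ satisfies an equation of the same form on the normal indices, and
$$|\dot{\mathsf m}-\mathsf L\mathsf m|\lesssim\sum_k\langle k\rangle^{\iota-1}|w^\perp_k|+E^2+d. \tag{8.5}$$

Move the finitely many entries of $\mathcal T$ with $jk<0$ into $B$. Then $\mathcal T$ is Hermitian for the weight $1/|j|$.

**Step 4: normal form.** We remove the Taylor terms of $B$ of degrees one to four by a substitution $w^\perp=(1+C(\zeta))\tilde w$. Here $C$ is a polynomial with $C(0)=0$. For a monomial of charge $l$, the divisor in the entry $(j,k)$ is
$$(\omega_j-\omega_k-l\cdot\boldsymbol\omega)/\Omega.$$
By (R1), (R3) and Lemma 2, its modulus is $\gtrsim\langle j-k\rangle$ except in two cases:

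- $l=0$ and $j=k$. We keep these terms as a diagonal matrix $\mathsf D_1(\zeta)$.
- $l=\pm\mathbf 1$ and $j-k=\pm n_*$. We keep the entries with $|k|>k_0$ as a matrix $B^{\rm res}$. The finitely many others can be removed for small $\epsilon$, by the last part of (R3).

By (8.2), the coefficients of $C$ lie in $\mathcal C_\iota$, and the Taylor remainder is $O(\epsilon^5)$ in $\mathcal M_\iota$.

The second exception first occurs in degree four. So $B^{\rm res}$ has norm at most $C_*k_0^{-1/2}\epsilon^4$ in the weighted space, with $C_*$ independent of $k_0$. Fix $k_0$ so large that this norm times $T$ is at most $\frac1{10}\log(1/\epsilon)$.

The matrix $\mathsf D_1$ is real. To see this, work modulo $\mathfrak J$, where the linear equation is diagonal. Insert the solution $\Phi_j$ of Lemma 5, and write its $j$-th component as $e^{i\hat\omega_ju}\mathsf w(\zeta)$, with $\mathsf w(0)\ne0$. Then
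$$i\hat\omega_j+\partial_u\log\mathsf w=ib_0\,(\mathsf D_0+\mathsf D_1)_{jj}.$$
The charge-zero part of this identity is $\hat\omega_j=\bar b_0(\mathsf D_0+\mathsf D_1)_{jj}$, and both $\hat\omega_j$ and $\bar b_0$ are real.

The substitution also produces the term $(1+C)^{-1}[\mathcal T,C]$, which we bound by (8.4). We arrive at
$$\dot{\tilde w}=i(\mathsf D_0+\mathsf D_1+\mathcal T+B^{\rm res}+\mathcal R)\tilde w+F,\qquad |\mathcal R_{jk}|\lesssim\epsilon^5\langle k\rangle^\iota\big(\langle k\rangle^{-1}+\langle j-k\rangle^{-1}\big).$$

**Step 5: the estimate.** The matrix $\mathsf D_0+\mathsf D_1+\mathcal T$ is Hermitian. We have
$$\frac{(\langle k\rangle/\langle j\rangle)^{1/2}}{\langle j-k\rangle}\lesssim\frac1{\langle j-k\rangle}+\frac1{(\langle j\rangle\langle k\rangle)^{1/2}}.$$
So the restriction of $\mathcal R$ to $|j|,|k|\le J$ has norm $O(\epsilon^5J^\iota\log J)=o(1/T)$ for $\|\cdot\|_*$. Since $|\tilde w_k|\lesssim E/\langle k\rangle$, the indices $|k|>J$ contribute a source of norm $O(J^{-1/4}E)$.

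Initially $\tilde w=0$. Gronwall's inequality gives
$$\|\tilde w\|_*\lesssim\epsilon^{-5}(d+\epsilon^{100}E).$$
The conjugating matrices are bounded for $\|\cdot\|_*$, up to tails of size $O(J^{-1/4}E)$. So $w^\perp$ obeys the same bound, and the right side of (8.5) is $O(\epsilon^{-6}(d+\epsilon^{100}E))$.

The frequencies $\hat\omega_{n_i}$ and $\varpi$ depend only on the conserved quantities $|\zeta_i|^2$. Hence the propagator of $\mathsf L$ grows at most linearly. Integrating (8.5) costs a factor $T^2\lesssim\epsilon^{-9}$, and the proposition follows. ∎

## 9. Proof of the theorem

We show that $\|W\|_{H^1}$ grows at most like $e^{3\lambda\tau/2}$. In contrast, while the solution stays in the hard phase, $W_y$ grows like $e^{2\lambda\tau}$ along one ray.

### Closing the bootstrap

Splitting the Fourier series at the optimal frequency gives $\|W\|_{L^2}^2\lesssim E\|w\|_*+E^2/J$. Also $\|W\|_{C^{1/4}}\lesssim\|W\|_{L^2}^{1/4}E^{3/4}$. Proposition 9 and Young's inequality then give
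$$\|W\|_{C^{1/4}}+E^2+d\lesssim\epsilon^5E+\epsilon^{-51}d. \tag{9.1}$$

Let $V=W_y$. By Lemma 8,
$$V_\tau=(b+\tilde b)V_y+2b_yV+F_1+f_y^{\rm seed},\qquad \|F_1\|_{L^{\mathsf p}}\lesssim E\|V\|_{L^{\mathsf p}}+\|W\|_\infty+d\quad(\mathsf p=2,\infty). \tag{9.2}$$

Consider the energy $\mathcal E=\int_0^{2\pi}e^{-\epsilon^5y}V^2dy$. The weight is smaller at the inflow end. So by (7.4), the boundary term in $\dot{\mathcal E}$ is at most $C\epsilon^{-5}$ times the square of (9.1). Since $b_y\le\lambda+C\epsilon^5$, we obtain
$$\dot{\mathcal E}\le3\lambda\mathcal E+C\epsilon^5E^2+C\epsilon^{-107}d^2.$$
By (9.1), $E^2\lesssim\sup_{\tau'\le\tau}\mathcal E+\epsilon^{-102}d^2$. Since $\epsilon^5T\to0$, Gronwall's inequality gives
$$E(\tau)\lesssim\epsilon^{-56}d\,e^{3\lambda\tau/2}=\epsilon^{N_1+9}e^{3\lambda\tau/2}. \tag{9.3}$$

For $\tau\le T+20$ this is $O(\epsilon^{N_1/4})$, which improves (7.2). By Lemma 1, the solution exists and is smooth up to $\tau=T+20$. Modulo constants, $h$ stays within $O(\epsilon)$ of the static solution in $H^1$. If $\mathcal G$ is close enough to $4\pi R_*^2$, this proves assertion 3.

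### The pressure becomes negative

Suppose that $p\ge0$ for $0\le\tau\le T$. We first show that $V$ is then bounded.

At the centre $\sigma^2=h_r^2/4$, so $h_r(0)\ge2$ by continuity. At the surface,
$$0\ge\partial_r\log\sigma^2=h_r(R)/\theta(R)+O(1).$$
Hence $V(0)\ge-C$ and $V(2\pi)\le C$. By (7.4), both endpoint values are bounded in modulus. Characteristics cross the interval in bounded time, so (9.2) gives
$$\|V(\tau)\|_\infty\le C\qquad(-1\le\tau\le T). \tag{9.4}$$
On $[-1,0]$ this bound comes from Lemma 1.

Now follow the exact ray $\dot y=-b-\tilde b$ from $y_0(-1)$. Whenever it reaches $y=0$, restart it at $y=2\pi$. Along this ray, modulo $2\pi$,
$$\dot\Theta=-\lambda\sin\Theta+O(\epsilon^5).$$
So $\Theta=O(\epsilon)$ throughout, and $b_y=\lambda+O(\epsilon^5)$ on the ray.

For $-1\le\tau\le0$, the ray stays within $O(E)\ll\epsilon^{130}$ of $y_0$. By (9.2) and (9.3), its value of $V$ at $\tau=0$ is $\epsilon^{N_1}(1+o(1))$.

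For $\tau\ge0$, (9.2) and (9.4) give
$$\dot V=(2\lambda+O(\epsilon^5))V+O(E)$$
along the ray. By (7.4), each reflection changes $V$ by $O(E)$. Using (9.3) and $\epsilon^5T\to0$, we find
$$e^{-2\lambda T}V(T)\ \ge\ \tfrac12\epsilon^{N_1}-C\epsilon^{N_1+9}\int_0^Te^{-\lambda\tau/2}d\tau\ \ge\ \tfrac14\epsilon^{N_1}.$$
So $V(T)\ge1/(4\epsilon)$, which contradicts (9.4). Therefore $p<0$ at some point with $0\le\tau\le T$.

### The initial data

On $0\le u\le5$, Lemma 1 bounds $h$ in $H^{s+9}$ uniformly in $\epsilon$. By interpolation with the $H^1$ bound, the difference between $h$ and the static solution with parameter $G(\epsilon)$ tends to zero in $C^{s+7}$ on this region.

Take as initial slice the polar slice that meets the centre at $u=3$. It lies within this region. If $\mathcal G$ is close enough to $4\pi R_*^2$ and $\epsilon$ is small, its data satisfy $\operatorname{dist}_s<\varepsilon$.

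The same closeness gives $p>0$ in the interior and $\partial_rp<0$ on the surface throughout $0\le u\le5$. This proves assertion 1. It also shows that the point of negative pressure lies to the future of the initial slice. The solution exists up to $\tau=T+20$, so it contains the whole polar slice through that point. This proves assertion 2. ∎
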